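\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Automorphy of $L$-Functions for Even Symmetric Products of the Kloosterman Sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every even $k$, we prove that the $L$-functions of the $k$-th symmetric product of the Kloosterman sheaf over the fields $\mathbb F_p$ are the Euler factors of an automorphic representation over $\Q$. In particular their product is entire. We calculate the $2$-adic monodromy of the associated motive, and prove the automorphy of regular polarized $2$-adic Galois representations whose image is a pro-$2$ group with connected irreducible Zariski closure.
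\end{abstract}

\section*{Introduction}

Let $p$ be an odd prime and let $\psi$ be a nontrivial additive character of $\mathbb F_p$. Let $\mathrm{Kl}_2$ be Deligne's rank $2$ sheaf on $\mathbb G_m$, whose trace at $a\in\mathbb F_p^\ast$ is $-\sum_{x\ne0}\psi(x+a/x)$, and let $j:\mathbb G_m\to\mathbb P^1$ be the inclusion. Put
$$M_k(p,T)=L(\mathbb P^1,j_\ast\mathrm{Sym}^k(\mathrm{Kl}_2),T).$$
Fu and Wan \cite{FW} calculate the constant in the functional equation of this polynomial. They expect that, for each $k$, one automorphic form accounts for all the $M_k(p,T)$. We prove this for all even $k$. The cases $k=2,4$ are trivial, so let $k=2m\ge6$. For $p>m$ the degree of $M_k(p,T)$ is $n_k=2[\frac{k-1}{4}]$.

The expectation was known for $k\le8$. The case $k=6$ is due to Hulek, Spandaw, van Geemen and van Straten \cite{HS}, and the case $k=8$, conjectured by Evans, to Yun and Vincent \cite{Y}. Some quadratic twists of low degree are treated in \cite{LTY}. For general $k$, Yun \cite{Y} constructs the Galois representations. Fres\'an, Sabbah and Yu \cite{FSY} show that their Hodge numbers are at most $1$, and deduce from \cite{PT} that they become automorphic over some totally real field. This gives the meromorphic continuation and the functional equation of the completed Euler product $\Lambda_k(s)$ studied by Broadhurst and Roberts. It gives neither automorphy over $\Q$ nor the absence of poles. Our main result supplies both.

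\begin{theorem}
For every even $k\ge6$ there is an automorphic representation $\Pi_k$ of $\GL_{n_k}(\mathbb A_\Q)$ such that
$$L\Big(\Pi_{k,p},s-\frac{k+1}{2}\Big)=M_k(p,p^{-s})^{-1}$$
for all $p>k/2$. It is cuspidal if $k\ne10,12$. For $k=10,12$ it is either cuspidal or the isobaric sum of two cuspidal representations of $\GL_2(\mathbb A_\Q)$.
\end{theorem}

\begin{corollary}
For every even $k$, the function $\Lambda_k(s)$ is entire and bounded in vertical strips. So are its twists by Dirichlet characters.
\end{corollary}

The corollary follows from local-global compatibility and the theory of Godement and Jacquet. Odd $k$ is not considered in this paper.

The proof takes place at the prime $2$. Let $V_k$ be the $2$-adic representation of $G_\Q$ constructed in \cite{FSY}, and let $\epsilon$ be the $2$-adic cyclotomic character. Section 1 establishes the following.

\begin{proposition}
The image of $G_{\Q(\sqrt{-1})}$ in $\GL(V_k)$ is a pro-$2$ group with connected Zariski closure. It is absolutely irreducible, except possibly if $k\in\{10,12\}$ and $V_k$ has two constituents of dimension $2$ as a representation of $G_\Q$.
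\end{proposition}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and let $c\in G_{F^+}$ be a complex conjugation. Call a representation $\rho$ of $G_F$ \emph{polarized} if, for some $w\in\Z$, there is a perfect symmetric pairing with $\langle\rho(g)a,\rho(cgc)b\rangle=\epsilon(g)^w\langle a,b\rangle$. Sections 2--4 establish the following case of the conjectures of Fontaine--Mazur and Langlands.

\begin{proposition}
Let $\rho:G_F\to\GL_n(\overline\Q_2)$ be continuous, polarized, unramified almost everywhere, and de Rham with distinct Hodge--Tate weights at each embedding. Suppose that $\rho$ is irreducible and that its image is a pro-$2$ group with connected Zariski closure. Then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb A_F)$.
\end{proposition}

These two propositions give Theorem 0.1. Indeed, $V_k$ has a symplectic form $(\,,)$ with multiplier $\epsilon^{-k-1}$, and $(a,cb)$ is a polarization over $\Q(\sqrt{-1})$. We apply Proposition 0.4 and descend to $\Q$ by \cite{BLGGT} Lemma 2.2.2. In the exceptional case, each constituent has the same Hodge--Tate weights as its twisted dual, so it is symplectic. Either it is induced from an algebraic Hecke character of $\Q(\sqrt{-1})$, or the same argument applies to it.

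The known lifting theorems in rank $n$ do not apply to $V_k$. Thorne's $2$-adic theorem \cite{T1} needs an irreducible residual representation. The theorem of Allen, Newton and Thorne \cite{ANT} needs an odd prime, ordinarity and a Steinberg place. For recent results in rank $2$, see \cite{T2}, \cite{DT} and \cite{OA}. The result of \S2 is a semistable form of potential diagonalizability, on which see \cite{BLGGT} and \cite{BLL}.

Several ideas in our proof come from elsewhere. Thorne \cite{T2} shows, for $\GL_2$, that a sufficiently deep congruence can replace residual irreducibility. Patching modules of unbounded rank along an ultrafilter is due to Pan \cite{Pa} and Newton--Thorne \cite{NT}, following Scholze. Lemma 3.2 is a version for families of the relative lifting method of Fakhruddin, Khare and Patrikis \cite{FKP}. Self-duality of patched modules is exploited by Manning \cite{Ma}, and our use of it recalls Ribet's level raising. The last step is Harris's tensor product trick, as in \cite{BLGGT}.

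Throughout, $E$ is a finite extension of $\Q_2$, enlarged whenever necessary. Its ring of integers is $\cO$, a uniformizer is $\varpi$, and $v(2)=1$.

\section{Calculation of the $2$-adic monodromy of $V_k$}

Let $f=\frac14\sum_{a=1}^k(y_a+y_a^{-1})$ on $\mathbb G_m^k$, let $\mathcal K=f^{-1}(0)$, and let $\iota$ be the involution $y\mapsto-y$. By \cite{FSY}, $V_k(1)$ is the part of $\mathrm{gr}^W_{k-1}H^{k-1}_c(\mathcal K_{\overline\Q},\Q_2)$ on which $\iota$ acts trivially and $S_k$ acts by the sign. We use the following results of \cite{FSY} (Theorem 1.8 and \S5).

(V1) $V_k$ is pure of weight $k+1$, symplectic with multiplier $\epsilon^{-k-1}$, and de Rham with distinct Hodge--Tate weights.

(V2) Let $q$ be an odd prime with $m/2<q\le m$. Inertia at $q$ acts through a nontrivial group of transvections. Their centre is the only Frobenius eigenline of weight $k$.

Since $k+1$ is odd, taking determinants shows that every subquotient of $V_k\otimes E$ has even dimension.

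The function $f$ is nondegenerate at infinity. Its critical points are the points of $\{\pm1\}^k$, and its critical values are the integers $-m,\dots,m$. Away from these values, the sign parts of the groups $H_k(\mathbb G_m^k,f^{-1}(t);E)$ form a lisse sheaf over $\Q$. Let $H$ be its fibre at the standard tangential base point at $0$.

\begin{lemma}
$H$ has a basis of vanishing cycles $\delta_{-m},\dots,\delta_m$ such that the monodromy around $i$ is $1+E_i$, where $E_i\delta_j=s_{ij}\delta_i$, $s_{ii}=0$, and
$$s_{e,e+1}=\pm s_{e+1,e}=\pm2\sqrt{(m-e)(m+e+1)}.$$
If $|i-j|=d>0$, then $s_{ij}$ is $\pm1/d!$ times the product of the numbers $s_{e'e}$ over the $d$ unit steps $e\to e'$ leading from $j$ to $i$.
\end{lemma}

\begin{proof}
Join the critical values to the base point through the upper half plane. The function $y+y^{-1}$ has two thimbles, both bounded by the two points of a fibre. So its Seifert matrix is triangular, with diagonal entries $\pm1$ and remaining entry $\pm2$. By the Thom--Sebastiani formula \cite{G}, the Seifert matrix of $f$ is the $k$-th tensor power of this matrix. The factors have odd degree, so on the sign part we get the $k$-th symmetric power. Write it in the orthonormal basis of monomials and apply the Picard--Lefschetz formula. The fibres have odd dimension, so $s_{ii}=0$.
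\end{proof}

\begin{lemma}
(i) For $\sigma\in G_{\Q(\sqrt{-1})}$ we have
$$\epsilon(\sigma)^{-m}\sigma\delta_j=\delta_j+\sum_in_{ij}(\sigma)s_{ij}\delta_i+R_j(\sigma)\delta_j.$$
Here $n_{ij}(\sigma)\in\Z_2$, and $R_j(\sigma)$ is a convergent $\Z_2$-linear combination of products of at least two $E_i$. If $i,j,0$ are distinct, then $n_{ij}$ modulo $4$ is, up to sign, the Kummer character of $(i-j)/i$.

(ii) Let $q$ be as in (V2). For some $g$ in the geometric monodromy group, $g\delta_q$ is an eigenvector of weight $-k$ for a decomposition group at $q$.
\end{lemma}

\begin{proof}
Since $(m-e)(m+e+1)$ is even and $v(d!)\le d-1$, we have $v(s_{ij})\ge3/2$. At a tangential base point at $j$, Galois acts on the vanishing cycle by $\epsilon^m$ times the discriminant character of a quadratic form $\sum\pm u_a^2$. That character is trivial over $\Q(\sqrt{-1})$. If $\gamma_j$ is the path from $j$ to the base point, it follows that $\sigma\delta_j=\epsilon(\sigma)^m\sigma(\gamma_j)\gamma_j^{-1}\delta_j$. The winding number of the loop $\sigma(\gamma_j)\gamma_j^{-1}$ around $i$ is read from its action on the roots of $t-i$. It is the Kummer cocycle of the ratio of the values of $t-i$ at the two ends. Expanding in the $E_i$ gives (i).

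A critical point with value $q$ reduces modulo $q$ to an ordinary double point of $\mathcal K$. \'Etale locally at that point, $f-q$ is a nondegenerate quadratic form in $k$ variables over $\Z_q$. Henselize $\mathbb A^1_{\Z_q}$ at the origin of the closed fibre, pass to the generic fibre, and remove $0,\pm q$. On this geometrically connected scheme, the vanishing cycles of these forms define a rank one subsheaf of our sheaf. Since $k$ is even, it is geometrically constant, of weight $-k$. Near $t=q$ it is the usual vanishing line. Its fibre at the base point gives (ii).
\end{proof}

Write $\overline H=H/E\delta_0$. This is the sign part of $H_k(\mathbb G_m^k,\mathcal K;E)$, so $\iota$ acts on it, commuting with $G_\Q$. We have $\iota\delta_j=\pm g_j\delta_{-j}$ with $g_j$ in the monodromy group. The torus and the double points of $\mathcal K$ contribute only Tate twists of Artin representations, which have even weight. Hence by Poincar\'e duality
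\begin{equation}
\mathrm{gr}^W_{1-k}\overline H^{\,\iota}\cong V_k(k)\otimes E,
\end{equation}
and the graded pieces of higher weight are Tate twists of Artin representations.

\begin{lemma}
Let $q\ge7$ be a prime with $q\equiv3\bmod4$ and $m/2<q\le m$. Let $U\subset\overline H$ be the smallest subspace which is stable under $G_\Q$ and $\iota$ and contains the vector $g\delta_q$ of Lemma 1.2. Then $\dim(\overline H/U)^\iota\le1$.
\end{lemma}

\begin{proof}
Call a unit step \emph{forward} if it leads away from $\pm q$. The forward steps are $j\to j+1$ for $j\ge q$, $j\to j-1$ for $0<j\le q$, and their mirror images. The other steps are \emph{backward}. A forward step is \emph{special} if it ends at $\pm x^2$ with $x\ge2$. Rescale the $\delta_j$, symmetrically in $j$, so that special steps have coefficient $\pm2$ and the other forward steps have coefficient $\pm2^{7/5}$. Let $L_1$ be the lattice they span.

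The valuations of two opposite steps add up to at least $3$. So $v(s_{ij})$ is the sum of the binary digits of $|i-j|$, plus a contribution from each step. The contribution is $0$ for a special step, $2/5$ for another forward step, at least $3/5$ for a backward step, and at least $1$ for the reverse of a special step. Among four consecutive steps at most one is special. Therefore:

(a) $v(s_{ij})=1$ for a special step. It is $7/5$ for the other forward steps, and for two consecutive forward steps of which one is special. It exceeds $7/5$ in all other cases.

(b) $v(s_{ij})>2$ if $|i-j|\ge3$, or if there are two backward steps.

(c) The entries of a product of two or more $E_i$ have valuation at least $12/5$.

For a special step $n_{ij}$ is even. Hence, for $\sigma\in G_{\Q(\sqrt{-1})}$, the operator
$$A_\sigma=2^{-7/5}(\epsilon(\sigma)^{-m}\sigma-1)$$
preserves $L_1$. It also preserves the inverse image $\widetilde U$ of $U$ in $H$. We treat the positive indices; the negative ones are symmetric. Write $j^+$ and $j^-$ for the successor and predecessor of $j$ in the forward direction. Let $\kappa_a\in\mathbb F_2$ be the value at $\sigma$ of the quadratic character of $a$. For $j\ge3$ we have $A_\sigma\delta_j\equiv\kappa_{j^+}\delta_{j^+}$ modulo $\varpi L_1$, except that before a square $i\ge4$,
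\begin{equation}
A_\sigma\delta_{i^{--}}\equiv\kappa_{i^-}\delta_{i^-}+\kappa_2\delta_i,\qquad
A_\sigma\delta_{i^-}\equiv\kappa_{2i^+}\delta_{i^+}.
\end{equation}
Terms with index beyond $m$ are omitted. For $j=q$ the contributions of the two directions are added. Note that $q\pm1$ is not a square.

Call a square $i=x^2\ge4$ \emph{exceptional} if $i^-$ is twice a square. Then $x$ is odd. It is not a square, because $z^4\pm1=2y^2$ has no solution with $z>1$ (Fermat, Euler). Let $\lambda_i$ be the coefficient of $\delta_i$ minus that of $\delta_{i^-}$. We claim that $v(\lambda_i(A_\sigma\delta_j))\ge3/5$, with strict inequality unless $j\in\{i^-,i\}$.

By (b) and (c), only the following terms need checking. The two terms from $j=i^{--}$ cancel modulo $2$, since $\kappa_{i^-}=\kappa_2$. The term from $i^+$ to $i$ and the terms of length two ending at $i^-$ have even $n$, so they have valuation at least $1$. The term from $i^-$ to $i$ is $\pm2^{-2/5}n_{i,i^-}$, with $n_{i,i^-}$ even. The term from $i$ to $i^-$ lies in $2^{3/5}n_{i^-,i}\cO$. This proves the claim.

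So the $A_\sigma$ preserve the lattice $L$ obtained by replacing $\delta_{i^-},\delta_i$ with $\delta_{i^-}+\delta_i$, $2^{3/5}\delta_i$, for each exceptional $i$ and its mirror image. Let $U_0$ be the image of $\widetilde U\cap L$ in $L/\varpi L$. It contains $\delta_q$, since $g\delta_q-\delta_q\in2L_1$. We show, moving forward, that it contains every basis vector with index between $2$ and $m$.

The two directions leaving $q$ can be separated. The square classes of $q-1$ and $q+1$ are independent. If moreover $q\pm2=x^2$, then $q\mp1=x^2\mp3$ is neither a square nor twice a square. So inertia at an odd prime factor of $q\mp1$ isolates $\delta_{q\mp1}$.

Away from the squares, we pass from $\delta_j$ to $\delta_{j^+}$ because $\kappa_{j^+}\ne0$ for some $\sigma$. At a square which is not exceptional, $\kappa_{i^-}$ and $\kappa_2$ are independent, and (2) gives both $\delta_{i^-}$ and $\delta_i$. At an exceptional square, (2) gives $\delta_{i^-}+\delta_i$, whose image under $A_\sigma$ is $\kappa_2\delta_{i^+}$ plus a multiple of $2^{3/5}\delta_i$. Let $\sigma$ generate tame inertia at a prime dividing $x$ to an odd power. Then $\kappa_2=0$, $n_{i^-,i}$ is even, and $n_{i,i^-}\equiv2\bmod4$. This gives $2^{3/5}\delta_i$. Taking $\kappa_2\ne0$ then gives $\delta_{i^+}$.

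By Nakayama's lemma, $\overline H/U$ is spanned by $\delta_1$ and $\iota\delta_1$.
\end{proof}

We can now prove Proposition 0.3.

\begin{proposition}
The image of $G_{\Q(\sqrt{-1})}$ in $\GL(V_k)$ is a pro-$2$ group with connected Zariski closure. It is absolutely irreducible, except possibly if $k\in\{10,12\}$ and $V_k$ has two constituents of dimension $2$.
\end{proposition}

\begin{proof}
In the basis of Lemma 1.1, each $\sigma\in G_{\Q(\sqrt{-1})}$ is congruent to $1$ modulo $2^{3/2}$. Its eigenvalues generate a torsion-free group, so the Zariski closure of the group generated by $\sigma$ is connected. The first assertion follows from (1).

Let $m\ge7$. A prime $q$ as in Lemma 1.3 exists by Breusch's theorem \cite{Br}. By weights, $(1+\iota)g\delta_q$ lies in $W_{1-k}\overline H$, and by (V2) its image in (1) lies on the centre $\Delta$ of the transvections at $q$. By Lemma 1.3, the translates of $\Delta$ span a subspace of $V_k\otimes E$ of codimension at most $1$, hence of codimension $0$. A proper subrepresentation does not contain $\Delta$. Being stable under the transvections, it is orthogonal to $\Delta$, and so to all its translates. Thus $V_k$ is absolutely irreducible. For $k=6,8$ this holds because $n_k=2$.

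It remains to exclude that $V_k$ is induced from $\Q(\sqrt{-1})$. In that case the monodromy operator at any prime $q\equiv3\bmod4$ would have even rank. This contradicts (V2) if $m\ge7$, and also if $m\le5$ (take $q=3$). For $k=12$ it would force the trace of Frobenius at $7$ to vanish. Modulo a prime above $13$, the six Kloosterman sums $t_a$ over $\mathbb F_7$ are $9,0,1,3,5,9$. By the trace formula in \cite{FSY} \S1.1, that trace is congruent to $-\sum_a(t_a^2-28)^6-1-7^6\equiv-2$.
\end{proof}

\section{Components of the local lifting spaces}

Let $K$ be a finite extension of $\Q_\ell$ whose residue field has $q$ elements. Let $\fX_K$ be the rigid generic fibre of the framed deformation ring of the trivial residual representation of rank $n$. If $\ell=2$, we take the semistable locus with fixed distinct Hodge--Tate weights.

On the semistable locus (for $\ell\ne2$, the locus of unipotent ramification), $\fX_K$ is formally smooth over the stack of pairs $(\Phi,N)$ with $N\Phi=q\Phi N$, together with the Hodge flags if $\ell=2$. It is equidimensional (\cite{K} \S3). Suppose that $\Phi$ has distinct eigenvalues $x_1,\dots,x_n$ at some point. For each pair $e=(i,j)$ with $x_j=qx_i$ at this point, let $L_e=x_j/x_i-q$, and let $N_e$ be the corresponding entry of $N$. Near the point, $\fX_K$ is smooth over the variety
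\begin{equation}
L_eN_e=0\quad\hbox{for all }e.
\end{equation}
We call the branch on which all $L_e$ vanish the \emph{distinguished branch}.

Write $r\sim r'$ if, for some finite $K'/K$, conjugates of the restrictions of $r$ and $r'$ lie on one geometrically irreducible component of $\fX_{K'}$. Equivalently, the restrictions are fibres of a family, semistable if $\ell=2$, over a geometrically integral affinoid. In one direction, exhaust the normalization of the component by affinoids. In the other, note that a family over an affinoid becomes trivial modulo any given power of $2$ on an open subgroup.

Let $X$ be the Fargues--Fontaine curve of $\mathbb C_2^\flat$, with scalars extended to $E$. We use the following facts from \cite{FF}. Every vector bundle is a sum of stable bundles $\cO(\mu)$, and becomes a sum of line bundles after enlarging $E$. The cohomology groups are Banach spaces, $H^0(X,\cO)=E$, and $H^1(X,\cO(\mu))=0$ if and only if $\mu\ge0$. The residue field of a closed point is an untilt of $\mathbb C_2^\flat$, so it has the same value group and residue field as $\overline E$.

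\begin{lemma}
Let $\cF$ be a vector bundle and $\cL$ a line bundle on $X$. There is a bundle $\cH$ such that the extensions with middle term isomorphic to $\cH$ are dense in $\Ext^1(\cL,\cF)$.
\end{lemma}

\begin{proof}
There is a unique $\lambda$ such that $\cF_{<\lambda}\oplus\cL$ has slope $\lambda$, where $\cF_{<\lambda}$ is the sum of the summands of slope less than $\lambda$. An extension of a semistable bundle of slope $\lambda$ by $\cF_{\ge\lambda}$ splits. So we may assume that $\cF=\cF_{<\lambda}$, and we must show that the classes $e$ with semistable middle term $\cH_e$ are dense.

Only finitely many middle terms are possible. In a given open set, choose $e$ so that the largest slope $\mu$ of $\cH_e$ is minimal, and then so that $\dim\Hom(\cO(\mu),\cH_e)$ is minimal. Suppose $\mu>\lambda$. For $\mu'\ge\mu$, the boundary map
$$\partial_e:\Hom(\cO(\mu'),\cL)\to\Ext^1(\cO(\mu'),\cF)$$
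has closed image and finite-dimensional kernel $\Hom(\cO(\mu'),\cH_e)$. For $\mu'>\mu$ it is injective, and remains so near $e$. For $\mu'=\mu$, suppose that $\partial_{e'}(\ker\partial_e)\not\subset\mathrm{im}\,\partial_e$ for some $e'$. Then $\partial_e+t\partial_{e'}$ has smaller kernel for small $t\ne0$, a contradiction.

So it suffices to show that the pairing
$$\Hom(\cO(\mu),\cH_e)\times\Ext^1(\cL,\cF)\to\Ext^1(\cO(\mu),\cH_e)$$
is nonzero. We may enlarge $E$ and replace $\cO(\mu)$ by a line bundle $\mathcal M$. A nonzero map $\mathcal M\to\cH_e$ has nonzero image in $\cL$. Hence both maps
$$\Ext^1(\cL,\cF)\to\Ext^1(\mathcal M,\cF)\to\Ext^1(\mathcal M,\cH_e)$$
are surjective. The last group is nonzero since $\cH_e$ is not semistable.
\end{proof}

By a \emph{path} we mean an affinoid which contains $0$ and $1$ and is obtained from the closed unit disc, with coordinate $s$, by removing finitely many open discs. Paths are geometrically integral, and a finite intersection of paths is a path.

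\begin{lemma}
Let $f_0,f_1:\cF\to\cH$ be inclusions of subbundles. There is a path over which $(1-s)f_0+sf_1$ is the inclusion of a subbundle.
\end{lemma}

\begin{proof}
The degeneracy locus of the pencil in $X\times\mathbb P^1$ misses $s=0$ and $s=1$, so it is finite over $X$. On a component dominating $X$, the function $1/s$ is integral over $H^0(X,\cO)=E$. The other components are closed points. So we must avoid finitely many values $s_0\ne0,1$, each lying in $\overline E$ or in the residue field of a closed point of $X$. For each of them with $|s_0|\le1$, there is an $\alpha\in\overline E$ with $|s_0-\alpha|<\min(|\alpha|,|\alpha-1|)$. Remove the open discs of this radius around the conjugates of $\alpha$.
\end{proof}

The curve $X$ is glued by Frobenius from a closed annulus. We choose the annulus with Fontaine's point $\infty$ in its interior. Let $\mathbf B$ be its Banach ring of functions over $\Q_2$, let $\mathbf B'$ be the ring of a boundary circle, and let $\mathrm{res},\varphi:\mathbf B\to\mathbf B'$ be the two maps. For an affinoid $E$-algebra $A$, a matrix $C\in\GL_n(\mathbf B'\widehat\otimes A)$ defines a family of bundles, whose sections are the solutions of $\mathrm{res}(a)=C\varphi(a)$. The map $\mathrm{res}-\varphi$ is surjective. By successive approximation, a family whose matrix is close to that of a trivial family is trivial.

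Now let $\ell=2$. Fix weights $h_{1,\tau}<\dots<h_{n,\tau}$ for $\tau:K\to E$, and a matrix $b=\mathrm{diag}(b_i)\in\GL_n(E)$ with $v(b_1)\le\dots\le v(b_n)$. Let $z=\mathrm{diag}(z_i)$, where $z_i$ has a pole of order $h_{i,\tau}$ at the point above $\infty$ indexed by $\tau$, and no other zero or pole on the annulus. Let $\mathsf U$ be the upper unipotent group. For $u\in\mathsf U(\mathbf B\widehat\otimes A)$, let $\cE(u)$ be the family with matrix $\mathrm{res}(uz)^{-1}b\,\varphi(uz)$. It is a modification at $\infty$ of the bundle defined by $b$. It depends only on the image of $u$ over $B_{\rm dR}^+/t^h$, for a fixed large $h$. It has a flag $\cE_i(u)$ whose graded line bundles $\cL_i$ do not depend on $u$.

Conversely, every family with an upper triangular matrix having the same diagonal is an $\cE(u)$. Indeed, the entries of $u$ are found one after another from equations
\begin{equation}
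b_j\,\mathrm{res}(u_{ij})-b_i\,\varphi(u_{ij})=\hbox{known terms}.
\end{equation}
These are solvable because $v(b_j/b_i)\ge0$, so that the relevant $H^1$ vanishes.

\begin{lemma}
The open set of $u\in\mathsf U(\mathbf B\otimes E)$ with $\cE(u)$ trivial has a dense subset with the following property. Any two of its elements are the values at $0$ and $1$ of an element $u_s$, defined over a path, such that the family $\cE(u_s)$ is trivial.
\end{lemma}

\begin{proof}
By (4), the $i$-th column of $u$ maps onto $\Ext^1(\cL_i,\cE_{i-1}(u))$. By Lemma 2.1 and induction, there are bundles $\cH_i$ such that $\cE_i(u)\cong\cH_i$ for all $i$, for a dense set of $u$. We choose these isomorphisms compatibly with determinants. Two such $u$ with $\cE(u)$ trivial give two chains of subbundles $\cH_1\to\dots\to\cH_n=\cO^n$. Interpolate each arrow by Lemma 2.2. We get a flag in the trivial family over a path, with graded pieces $\cL_i$, and hence a family $\cE(u_s)$. The choices of an adapted basis and of solutions of (4) are successive affine linear problems. Subtracting linear interpolations, we can prescribe their values at $0$ and $1$.
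\end{proof}

\begin{proposition}
Let $r:G_K\to\GL_n(E)$ be continuous, and de Rham with distinct weights if $\ell=2$. After a finite extension of $K$, there is a sum of characters $d$, crystalline if $\ell=2$ and unramified otherwise, with the following property. Over every further finite extension, $d$ has distinct Frobenius eigenvalues, and the component of $\fX_K$ containing the distinguished branch at $d$ contains a conjugate of $r$.
\end{proposition}

\begin{proof}
Extend $K$ so that $r$ is a semistable point of $\fX_K$. By smoothness and Baire's theorem, a component through $r$ contains a point $r_1$ with the following properties. The eigenvalues of $\Phi$ are $a,qa,q^2a,\dots$ on each Jordan block of $N$. No ratio of eigenvalues from different blocks is a root of unity times a power of $q$. If $\ell=2$, the Hodge flags are opposite to all $\Phi$-stable flags.

These properties survive extension of $K$, and the distinguished branch is the only branch at $r_1$. On the locus where $\Phi$ has these fixed eigenvalues, the component containing the distinguished branch is locally constant. So it suffices to join $r_1$ to a sum of characters, after extending $K$, by a chain of connected families with constant eigenvalues. If $\ell\ne2$, take $(\Phi,sN)$.

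Let $\ell=2$. After enlarging $E$, the $(\varphi,N)$-module of $r_1$ is obtained by extension of scalars from a pair $(b,N)$, with $b$ as above and $N$ upper triangular. Put $\xi=\log([2^\flat]/2)\in B_{\rm dR}^+$. Suppose given a multiple $N'$ of $N$ over $A$, and $u'\in\mathsf U(K'\otimes A)$. Translating the split filtration by $u'$, we get a family of filtered $(\varphi,N)$-modules. By \cite{FF} Chapter 10, its $G_{K'}$-equivariant bundle is $\cE(\exp(\xi N')u')$, with the appropriate sign of $\xi$. If this family of bundles is trivial, its sections form a family of semistable representations over $A$ with the given filtered modules.

By weak admissibility, $(v(b_i))_i$ is a rational convex combination of the permutations of the average of the vectors $(h_{i,\tau})_i$. Extend $K$ by a degree divisible by the denominators, and assign the permutations to the extensions of each $\tau$ in these proportions. The resulting split filtration makes each eigenline of $b$ admissible. This defines $d$. By smoothness, $d$ is joined in a crystalline family with the same $b$ to a point $d_1$ whose Hodge flags are opposite to the standard flag.

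The representations $d_1$ and $r_1$ give two elements $u$ with $\cE(u)$ trivial. By Lemma 2.3, two elements close to them are joined by a trivial family $\cE(u_s)$. Since $\overline\Q_2$ is dense in $B_{\rm dR}^+/t^h$ \cite{Co}, we can approximate $\exp(-s\xi N)u_s$ by some $u'_s\in\mathsf U(K'\otimes A)$ without losing triviality. This gives a family of semistable representations of $G_{K'}$ with Frobenius $b$ and monodromy $sN$. The matrices $u'_0$ and $u'_1$ are close, over $B_{\rm dR}^+/t^h$, to those of $d_1$ and $r_1$. So the linear segments joining them to $d_1$ and $r_1$ also give trivial families. This completes the chain.
\end{proof}

\section{Families of patched Galois representations}

Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite{CHT} \S2.1. A polarized representation extends to a homomorphism $G_{F^+}\to\cG_n(E)$, denoted by the same letter. It sends each complex conjugation to some $(J,1)\jmath$ with $J$ symmetric. In a basis of a stable self-dual lattice, it takes values in $\cG_n(\cO)$. In this section $w=1-n$.

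By a \emph{base change} we mean a tower of solvable totally real extensions of $F^+$. We may require finitely many completions to contain given local fields, and we always keep unchanged the images of $\epsilon$ and of the representations at hand (\cite{CHT} Lemma 4.1.2). Automorphy of an irreducible representation is not affected by such a base change (\cite{BLGGT} Lemma 2.2.2). Put $G_\infty=G_{F(\mu_{2^\infty})}$.

Suppose that $F/F^+$ is unramified at all finite places. Let $S$ be a finite set of places of $F^+$ split in $F$, containing those above $2$ and an odd place $v_0$. We choose a place of $F$ above each split place. Let $x$ be polarized, automorphic, unramified outside $S$ and semistable at $S$. Assume that the elements of $x(G_\infty)$ with distinct eigenvalues span $M_n(E)$. Then $x(G_\infty)$ is enormous, and $H^1_f(F^+,\mathrm{ad}\,x)=0$ by \cite{NT} Theorem A.

Choose $\gamma_1,\dots,\gamma_g\in G_\infty$ such that each $x(\gamma_i)$ has distinct eigenvalues, and order the eigenvalues. Let $Q_N$ be a set of $g$ split places, of norm $1$ modulo $2^N$, whose Frobenius elements tend to the $\gamma_i$ in $G_{F,S}$. Take the field cut out by the semisimplified reduction of $x$, and its maximal pro-$2$ extension unramified outside $S\cup Q_N$. Let $G_N$ be the Galois group of this extension over $F^+$. By class field theory, the $G_N$ have boundedly many generators.

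Fix a nonprincipal ultrafilter. For each $j$, the quotients of the $G_N$ by the $j$-th Frattini subgroups of their pro-$2$ parts have a finite ultraproduct. Let $\mathbf G$ be the inverse limit of these groups. It is topologically finitely generated and receives the decomposition groups at $S$ and at infinity. It contains commuting elements $\sigma_i,\tau_i$, coming from Frobenius and tame inertia at $Q_N$. A representation of $\mathbf G$ which kills the $\tau_i$ is a representation of $G_{F^+,S}$.

Let $M_N$ be the module of $\cO$-valued modular forms, of the weight of $x$, on the definite unitary group of $\sum z_a\bar z_a$. The level is hyperspecial outside $S\cup Q_N$, Iwahori at $S-\{v_0\}$, and pro-$v_0$ Iwahori at $v_0$. At $Q_N$ it is the kernel of the map from the Iwahori subgroups onto the $2$-part $\Delta_N$ of their residual tori. Let $T_N$ be the algebra generated by the unramified Hecke operators at split places and the Bernstein operators at $Q_N$. We localize $M_N$ and $T_N$ at the maximal ideal given by $x$. The following facts are standard (\cite{CHT} \S3.3, \cite{La}, \cite{Ca}, \cite{NT} \S\S3--4).

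(H1) $M_N$ is free over $\cO[\Delta_N]$. Its coinvariants are the forms of Iwahori level at $Q_N$.

(H2) The unramified operators generate a reduced algebra, which carries a conjugate self-dual determinant in the sense of \cite{Ch}. Its points are semistable above $2$, with the weights of $x$, and are compatible with the local Langlands correspondence up to semisimplification. At a place of $Q_N$, the determinant is the sum of the $n$ characters given by the Bernstein operators.

By \cite{Ch} \S3, the $T_N$ have boundedly many generators. Put $\Lambda=\cO[[\Z_2^{ng}]]$, with augmentation ideal $\mathfrak a$. Define
$$T=\varprojlim_j\ \mathrm{ulim}_N\,T_N/\mathfrak m_{T_N}^j,\qquad M=\varprojlim_j\ \mathrm{ulim}_N\,M_N/\mathfrak m_\Lambda^j,$$
where $\mathrm{ulim}$ denotes the ultraproduct. Then $T$ is a complete noetherian local $\Lambda$-algebra, and it carries a determinant of the index two subgroup of $\mathbf G$. The module $M$ is topologically free over $\Lambda$, possibly of infinite rank. The ring $\prod T_N$ acts on $M$, but $T$ need not. Let $R_x$ be the ring of deformations of $x:\mathbf G\to\cG_n(E)$, with fixed multiplier, which are semistable above $2$.

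\begin{lemma}
(i) The point $x$ lies on a unique irreducible component $Z$ of $\mathrm{Spec}\,T$. The completed local ring of $Z$ at $x$ is $R_x$, and it has dimension $ng$.

(ii) Consider a family of representations of $\mathbf G$ over an integral affinoid, with fixed multiplier and semistable above $2$, which has $x$ as a fibre. The determinant of each fibre comes from a point of $Z$.

(iii) If such a fibre $y$ is irreducible and kills the $\tau_i$, and each $y(\gamma_i)$ has distinct eigenvalues, then $y$ is automorphic.
\end{lemma}

\begin{proof}
Let $\mathcal T\to\mathcal W$ be the map of reduced generic fibres given by $\Lambda\to T$. Let $\rho$ be an absolutely irreducible point of $\mathcal T$, and let $A_\rho$ be the $\Z_2$-order spanned by its image. For each $j$ and almost all $N$, the function $\tr\,\rho\bmod2^j$ is a specialization of the trace over $T_N$. So the module spanned by its translates is a quotient of a lattice in a sum of the representations in (H2). This module surjects onto $A_\rho/2^{j-j_0}$, with $j_0$ independent of $j$. A representation all of whose torsion quotients are quotients of semistable lattices with bounded weights is semistable \cite{Li}. So $\rho$ is semistable above $2$.

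Near $x$ the determinant comes from a family of representations, which is semistable by \cite{BC}. By Hensel's lemma the Bernstein operators are determined by it. We get maps
$$\widehat\cO_{\mathcal W,0}\to R_x\to\widehat\cO_{\mathcal T,x},$$
of which the second is surjective. The first is surjective too. Its relative tangent space is the geometric adjoint Selmer group of $x$, which equals $H^1_f=0$ because $x$ is pure. So $\mathcal T\to\mathcal W$ is a closed immersion near $x$.

Let $Y=\mathrm{Sp}\,A$ be an affinoid over $\mathcal W$. Let $\mathbf T_Y$ be the closed $A$-algebra of operators on $M\widehat\otimes_\Lambda A$ generated by $\prod T_N$. Choose finitely many $X_a\in\prod T_N$ which, with $\varpi$, generate the maximal ideal of every $T_N$. At a point of the Berkovich spectrum of $\mathbf T_Y$ where all $|X_a|<1$, the evaluation of $\prod T_N$ factors through $T$. So such points map continuously to $\mathcal T\times_{\mathcal W}Y$.

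Let $\mathcal U$ be a compact open subset of $\mathcal T\times_{\mathcal W}Y$. Its inverse image is open and closed. By Shilov's theorem (\cite{Be} 7.4.1), it defines an idempotent $e_{\mathcal U}\in\mathbf T_Y$, compatibly with passage to fibres. The matrix entries of $e_{\mathcal U}$ generate an idempotent ideal of $A$. Hence, if $Y$ is connected, $e_{\mathcal U}$ is nonzero on all fibres or on none.

Call a rigid point $z$ of $\mathcal T$ \emph{spectral} if it comes from the spectrum of $\mathbf T_Y$ for $Y=z$. The point $x$ is spectral, as it is the limit of eigensystems occurring in the $M_N$. Take for $Y$ a small polydisc around $0$, and for $\mathcal U$ the part of $\mathcal T$ near $x$ above it. Then $\mathcal U\to Y$ is surjective. So both maps above are isomorphisms, which proves (i).

Let $P$ be the universal deformation ring of the residual determinant. Then $T$ is finite over $P$. By (i), the kernel of $P\to\cO(Z)$ vanishes in $R_x$. So it vanishes in the completion of the affinoid at $x$, and hence on the affinoid. This proves (ii).

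Let $Z^\circ$ be the locus in the generic fibre of $Z$ where $\mathcal T\to\mathcal W$ is \'etale. It is Zariski open and contains $x$, so it is connected and dense. For a connected affinoid $Y\subset Z^\circ$, the diagonal is a compact open subset of $\mathcal T\times_{\mathcal W}Y$. It follows that every rigid point of $Z^\circ$ is spectral.

Suppose that $y$ is not automorphic. Choose a polynomial $t$ in finitely many unramified Hecke operators which is nonzero at $y$, and which vanishes on the finitely many eigensystems that are unramified at $Q_N$. Put
$$h_N=t\prod_{v\in Q_N}\prod_{a\ne b}(\alpha_{v,a}-q_v\alpha_{v,b}),$$
where the $\alpha_{v,a}$ are the eigenvalues of the chosen Frobenius lift. A ramified representation with Iwahori fixed vectors has two eigenvalues with ratio $q_v$. So $h_N$ kills $M_N/\mathfrak a$, and $(h_N)$ acts on $M$ by a matrix with entries in $\mathfrak a$. Its image $h\in T$ therefore satisfies $|h(z)|\le\max_{a\in\mathfrak a}|a(z)|$ at all spectral points. By continuity this holds on $Z$, so $h(y)=0$. But $h(y)$ is, up to sign, $t(y)$ times the product of the discriminants of the $y(\gamma_i)$. This contradiction proves (iii).
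\end{proof}

We next construct families of representations of $\mathbf G$. Let $B$ be a flat $\cO$-algebra topologically of finite type, and let $I$ be an ideal with $B/I$ flat. Suppose given local representations $r_v$ into $\cG_n(B)$ for $v\in S$ and $v|\infty$, an integer $C\ge1$, and a homomorphism $r_0:G_{F^+,S}\to\cG_n(B/2^{C+1})$ which is congruent to $x$ modulo $\varpi$ on $G_F$. All multipliers are that of $x$.

A \emph{solution} over a quotient $B'$ of $B$ consists of a homomorphism $r:\mathbf G\to\cG_n(B')$, matrices conjugating each $r_v$ to the restriction of $r$, and elements $t_{i,a}\in B'$ with
$$r(\tau_i)=1+\sum_{a=0}^{n-1}t_{i,a}r(\sigma_i)^a.$$
We require $r\equiv r_0$ and $t_{i,a}\equiv0$ modulo $2^{C+1}$. Consider the following condition.

$(\ast)$ Let $J$ be any $B/2^{C+1}$-module, with Pontryagin dual $J^\vee$. Then $2^C$ kills each class $\kappa\in H^1(G_{F^+,S},M_n(J^\vee)(1))$ such that $\tr(r_0(\gamma_i)^a\kappa(\gamma_i))=0$ for all $i$ and $a$.

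\begin{lemma}
If $(\ast)$ holds, every solution modulo $2^{2C+1}I$ is congruent modulo $2^{C+1}I$ to a solution over $B$.
\end{lemma}

\begin{proof}
Take a solution modulo $2^jI$, with $j\ge2C+1$. It suffices to lift its reduction modulo $2^{j-C}I$ to a solution modulo $2^{j+1}I$. Since $2^lB\cap I=2^lI$, we may do this modulo a high power of $2$. The solution and all its possible lifts then factor through a fixed Frattini quotient. So we may replace $\mathbf G$ by $G_N$, for a suitable large $N$.

Put $J=I/2^{C+1}I$. The local representations at $Q_N$ can be lifted, by lifting $r(\sigma_i)$ and the $t_{i,a}$. The obstruction to lifting the solution modulo $2^{j+C+1}I$, with all local lifts prescribed, lies in $H^2_c(G_{F^+,S\cup Q_N},M_n(J))$. Changing the lifts at $Q_N$ changes it by the images of the unramified classes and of the classes $\tau_i\mapsto\sum t_ar_0(\gamma_i)^a$, $t_a\in J$. By Poitou--Tate duality, the quotient of $H^2_c$ by these images is dual to the group in $(\ast)$. So it is killed by $2^C$.

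The obstruction we need is the image of this one under
$$2^jI/2^{j+C+1}I\to2^{j-C}I/2^{j+1}I.$$
This map is multiplication by $2^C$ on $J$, so the obstruction vanishes.
\end{proof}

\begin{lemma}
Let $C_1=v(\epsilon(\gamma)-1)<\infty$ for some $\gamma\in G_F$. In each of the following cases, $(\ast)$ holds for a suitable finite family of $\gamma_i$ in $\Omega$.

(i) $\Omega$ is dense in $G_\infty$, the $B$-span of $r_0(G_\infty)$ contains $2^{C_0}M_n$, and $C=3C_0+C_1$.

(ii) $r_0=x$, $C=C_1$, and $\Omega$ is the set of elements of $G_\infty$ with distinct eigenvalues in the reduction $\bar x$. Moreover $\bar x(\Omega)$ spans $M_n(\cO/\varpi)$, and $H^1(\bar x(G_\infty),M_n(\cO/\varpi))=0$.
\end{lemma}

\begin{proof}
All the cocycles in $(\ast)$ factor through one finite quotient of $G_{F^+,S}$, which does not depend on $J$. Let the $\gamma_i$ represent the image of $\Omega$ in it. The traces in $(\ast)$ then vanish on all of $\Omega$.

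In case (i), $\partial(g)=\kappa(g)r_0(g)$ extends to a derivation of $B[G_\infty]$ with $\tr\,\partial=0$. If $r_0(a)=0$, then $\tr(r_0(b)\partial(a))=0$ for all $b$, so $2^{C_0}\partial(a)=0$. Choose $a_{ij}$ with $r_0(a_{ij})=2^{C_0}e_{ij}$, and put $X=\sum_i\partial(a_{i1})e_{1i}$. Apply the last remark to $ga_{i1}-\sum_jr_0(g)_{ji}a_{j1}$. We get
$$2^{2C_0}\partial(g)=2^{C_0}(Xr_0(g)-r_0(g)X).$$
So $2^{2C_0}\kappa$ is trivial on $G_\infty$.

In case (ii), put $C_0=0$. We claim again that $\kappa$ is trivial on $G_\infty$. By d\'evissage we may assume that $\varpi J^\vee=0$. If $h\in G_\infty\cap\ker\bar x$ and $g\in\Omega$, then $hg\in\Omega$, so $\tr(\bar x(g)\kappa(h))=0$. Hence $\kappa(h)=0$, and the claim follows from the vanishing of $H^1$.

In both cases, $2^{C_0}$ times a matrix fixed by $G_\infty$ is scalar. So $2^{3C_0}\kappa$ comes from a class of the abelian group $\mathrm{Gal}(F(\mu_{2^\infty})/F^+)$ with values in the scalars. Such a class is killed by $\epsilon(\gamma)-1$.
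\end{proof}

\begin{lemma}
Let $G_{F^+}\to\Gamma$ be a surjection onto a finitely generated, virtually pro-$2$ group. Let $\Gamma'\to\Gamma$ be a surjection whose kernel is a finite $2$-group. Let $\mathcal C$ be a union of conjugacy classes of involutions in $\Gamma'$ whose image contains the complex conjugations. After a base change, there is a surjective lift $G_{F^+}\to\Gamma'$ which sends all complex conjugations into $\mathcal C$.
\end{lemma}

\begin{proof}
By induction we may assume that the kernel $W$ is an $\mathbb F_2$-vector space. The obstruction in $H^2(F^+,W)$ vanishes at the real places and at almost all finite places. A base change makes it locally trivial. A further quadratic base change kills it. Indeed, restriction on locally trivial classes is dual to corestriction on the locally trivial classes in $H^1(W^\vee(1))$. Those are inflated from the finite group acting on $W^\vee(1)$, so corestriction multiplies them by $2$.

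The lifts form a torsor under the cocycles with values in $W$. We can prescribe a class in $H^1(F^+,W)$ at finitely many places with cyclic decomposition groups on $W^\vee(1)$ (\cite{NSW} \S9.2). At the real places we arrange that complex conjugation goes into $\mathcal C$. At some auxiliary places, split in the field cut out by $W$, we arrange that the inertia groups generate $W$.
\end{proof}

\begin{proposition}
Let $x,y:G_{F^+}\to\cG_n(\cO)$ be polarized, with the same multiplier, unramified almost everywhere, and congruent modulo $\varpi$ on $G_F$. Suppose that

(a) $x$ is automorphic, and $x\sim y$ at every finite place of $F$;

(b) $x$ and $y$ are absolutely irreducible on $G_\infty$;

(c) the elements with distinct eigenvalues in both $x$ and $y$ are dense in $G_\infty$.

\noindent Then $y$ is automorphic.
\end{proposition}

\begin{proof}
After a base change, we have a set $S$ as above which serves for both $x$ and $y$. Let $\Gamma$ be the image of $(x,y,\epsilon)$. Choose a complex conjugation at each real place, and finitely many topological generators of the image of $G_F$. Among the latter, include elements of $G_\infty$ which span $M_n(E)$ under $x$ and under $y$. Let $\Psi$ be the corresponding free product of groups $\Z/2$ and $\Z$.

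On each generator, interpolate linearly between the matrices of $x$ and $y$. Symmetric matrices remain symmetric. Choose a path $Y_0$ on which all these matrices have unit determinant and the chosen elements of $G_\infty$ still span. Let $B_0$ be its ring of power-bounded functions. We get $r_s:\Psi\to\cG_n(B_0)$. The two polarizations intertwine the same residual representations, and so does their interpolation. Hence $r_s\equiv x\bmod\varpi$ on the index two subgroup of $\Psi$, and the image of $r_s$ is relatively compact. The chosen elements span a module containing $2^{C_0}M_n(B_0)$ for some $C_0$. Let $C$ be as in Lemma 3.3 (i), and put $a=2C+1$. Later base changes do not alter these constants.

Let $I_0\subset B_0$ be the ideal of $\{0,1\}$. Let $\Gamma'$ be the closure of the image of $\Psi$ in $\cG_n(B_0/2^aI_0)\times\Z_2^\times$. The kernel of $\Gamma'\to\Gamma$ is a finite $2$-group. By Lemma 3.4, after a base change there is a surjection $G_{F^+}\to\Gamma'$ which lifts $(x,y,\epsilon)$, and under which each complex conjugation lifts to an involution $r_v$ over $B_0$.

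For $v\in S$, choose by (a) a family $r_v$ over a geometrically integral affinoid $Y_v$ joining $x$ to $y$. Put $Y=Y_0\times\prod Y_v$. Let $B\supset B_0$ be an integral model, and let $I$ be the ideal of the two marked points. Conjugating $r_v$ by an invertible matrix on $Y_v$, after shrinking $Y_v$ if necessary, we may assume that its two fibres are exactly the restrictions of $x$ and $y$.

After one more base change, the map to $\Gamma'$ is unramified outside $S$, and both this map and $r_v$ are trivial modulo $2^a$ on the decomposition group at each $v\in S$. They also agree modulo $I$. Since $2^aB\cap I=2^aI$, we have a solution modulo $2^aI$, with all $t_{i,a}=0$. Choose the $\gamma_i$ by Lemma 3.3 (i), with $\Omega$ the set in (c). Lemma 3.2 gives a family over $Y$ with fibres $x$ and $y$. We conclude by Lemma 3.1 (iii).
\end{proof}

\section{Automorphy of representations with pro-$2$ image}

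To apply Proposition 3.5, we need automorphic representations on prescribed local components.

\begin{proposition}
Let $F/F^+$ and $S$ be as in \S3, and let $D$ be divisible by $4$. For $v\in S$, let $r_v$ be a local representation of rank $D$, de Rham with distinct weights if $v|2$. After a base change, there are

(a) an abelian CM extension $F_1/F$ of degree $D$, split above $S$ and linearly disjoint from $F(\mu_{2^\infty})$, and a polarized character $\theta_0$ of $G_{F_1}$;

(b) a polarized automorphic representation $\rho'$ of $G_F$, whose reduction is irreducible and equal to $\Ind_{F_1}^F\bar\theta_0$, and whose Zariski closure contains $\mathrm{SL}_D$,

\noindent such that $\rho'\sim r_v$ above $S$ and $\rho'$ is unramified elsewhere.
\end{proposition}

\begin{proof}
\emph{Step 1. A monomial representation.} Write $D=2^aD_0$ with $D_0$ odd. The group $P=(\mathbb F_{2^a}\rtimes\mathbb F_{2^a}^\times)\times\Z/D_0$ acts on $D$ points, with stabilizers of odd order. Since $a\ge2$, any point is carried to any other by an element of odd order. Choose a totally real extension of $F^+$ with group $P$, linearly disjoint from $F(\mu_{2^\infty})$. Let $F_1/F$ be the extension of degree $D$ given by a stabilizer.

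After a base change, $S$ splits in these extensions, and Proposition 2.4 provides sums of characters $d_v$. Fix an odd integer $e_0>2D^3$. By \cite{CHT} Lemma 4.1.6, there is an algebraic character $\theta_0$ of $G_{F_1}$ with $\theta_0\theta_0^c=\epsilon^{1-D}$, whose Hodge--Tate weights above each $v|2$ are those of the characters in $d_v$. By prescribing tame ramification at an auxiliary place, we arrange that the image of $G_\infty$ under $x=\Ind\,\theta_0$ contains the diagonal group $\mu_{e_0}^D$. Over the cyclic extension with group $\mathbb F_{2^a}^\times$, the representation $x$ is irreducible and induced from an abelian extension. So $x$ is automorphic, by Arthur--Clozel and descent.

The hypotheses of Lemma 3.3 (ii) hold. In a coset of $\mu_{e_0}^D$ above an element of odd order of $P$, more than half of the matrices have distinct eigenvalues modulo $\varpi$. These span the monomial matrices of that shape. Moreover, the diagonal part of $\bar x(G_\infty)$ has odd order. So the $H^1$ in question is the $H^1$ of $P$ with values in the permutation module, which vanishes by Shapiro's lemma.

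Make a base change so that $x$ is unramified outside $S$, and so that at $v\in S$ the characters of $x$ and $d_v$ differ by unramified characters which are trivial modulo $2^{2C+1}$. Interpolating these linearly gives local families over $B=\cO\langle s\rangle$. For each element of $P$, add to $S$ a split place whose Frobenius lifts that element and has distinct eigenvalues under $x$. At these places take the constant family.

Apply Lemmas 3.2 and 3.3 (ii) with $I=(s)$. We get a family of representations of $\mathbf G$ joining $x$ to a point $z$, whose restrictions at the original places are the $d_v$. By Lemma 3.1, $z\in Z$.

\emph{Step 2. The deformation ring at $z$.} Add framings at $S$. At each point of our family, the global deformation functor is formally smooth over the product of the local ones. To see this, take a small extension $A'\to A$ of Artin $E$-algebras, a global deformation over $A$, and local lifts over $A'$. The image of $\tau_i$ is a polynomial in that of $\sigma_i$, whose eigenvalues are distinct modulo $\varpi$. Choose an order $B\subset A'$ with nilradical so large that all the data are integral and constant modulo $2^{2C+1}$. Then apply Lemma 3.2 with $I=\ker(B\to A)$.

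The relative dimension is constant along the family. By (3), the framed deformation ring at $z$ is
$$R=E[[L_e,N_e,X_1,X_2,\dots]]/(L_eN_e),$$
where $e$ runs over the pairs at all places of $S$. By Lemma 3.1 (i), its dimension is $ng$ plus the number of framing variables. Its branches are indexed by the sets $J$ of pairs for which $L_e=0$.

Since $q_v\equiv1$ and the eigenvalues at $Q_N$ are distinct modulo $\varpi$, the forms in $M_N/\mathfrak a$ are unramified at $Q_N$. So their rank is bounded. Hence $M$ and $T$ are finite over $\Lambda$, and $T$ acts on $M$. As $\bar x$ is absolutely irreducible, the determinants over $T_N$ and $T$ come from representations satisfying the local conditions. Thus $R$ surjects onto the framed completion of $T$ at $z$.

Let $\widehat M$ be the framed completion at $z$ of the summand of $M[1/2]$ fixed by the Iwahori subgroup at $v_0$. It is a maximal Cohen--Macaulay $R$-module, so its support is a union of branches. The support contains the germ of $Z$. This is the branch $J=\emptyset$, because the monodromy operators vanish near $x$.

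The Iwahori--Hecke algebras at $S$ act on $\widehat M$. By (H2), their centres act through the Frobenius eigenvalues, which are distinct at $z$. So $\widehat M$ is a sum of weight spaces $\widehat M_\omega$ for the Bernstein operators, where $\omega$ runs over the orderings of the eigenvalues at each place.

\emph{Step 3. Multiplicity one.} We claim that each $\widehat M_\omega$ has generic rank at most $1$ on each branch. A branch in the support belongs to a component $Z'$ of $\mathrm{Spec}\,T$ which is finite and surjective over $\mathrm{Spec}\,\Lambda$. Since $R$ is reduced, $T$ is generically reduced along $Z'$. The characters $\chi$ of finite order are Zariski dense in $\mathrm{Spec}\,\Lambda$. So we can choose a point $\zeta\in Z'$ above such a $\chi$, outside any given proper closed subset, at which $T[1/2]$ is \'etale over $\Lambda[1/2]$.

The modules $M_N\otimes\chi$ have bounded rank and converge to $M\otimes\chi$. So some of their eigensystems $\zeta_N$ tend to $\zeta$. For almost all $N$ there is only one, since the normalized difference of two would converge to a nonzero tangent vector to the fibre of $T$ at $\zeta$. It corresponds to an automorphic representation $\pi$ with cuspidal base change, which has multiplicity one (\cite{La} Th\'eor\`emes 5.4 and 5.9). For general $\zeta$, the modules of Iwahori fixed vectors of the $\pi_v$ have regular central character, so their weight spaces have dimension at most $1$. This proves the claim.

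\emph{Step 4. Self-duality.} Conjugation $g\mapsto\bar g$ is an automorphism of the unitary group, and at a split place it is $g\mapsto{}^tg^{-1}$. Let $w_0$ be the long Weyl element at $S\cup Q_N$, and let $(\,,)$ be the contravariant form on the coefficient module. Consider the pairing $\sum_g(\phi(g),w_0\phi'(\bar gw_0))$ on modular forms, where each term is divided by the order of the stabilizer, which is odd. It is perfect up to a power of $2$ independent of $N$. The adjoint of the double coset of $h$ is that of $w_0{}^thw_0$.

Compose the pairing with the invertible Hecke operator $T_{w_0}^{\pm1}$. By the braid relations, for one choice of sign the Bernstein operators and the operators $T_s$ of the simple reflections become self-adjoint. The unramified operators are self-adjoint too. Summing over $\Delta_N$ and passing to the limit, we get a perfect $\Lambda[1/2]$-valued pairing on $M[1/2]$ with the same properties.

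\emph{Step 5. Every branch is in the support.} Suppose that the branch $J$ is in the support and $J\cup\{e\}$ is not. Localize at the generic point of their intersection. Then $\widehat M$ becomes a free module over the local ring of the branch $J$, which is a discrete valuation ring with uniformizer $L_e$. The dualizing module of this ring is free, so Step 4 gives a perfect pairing with values in it. The weight spaces are orthogonal, and have rank at most $1$.

Let $s$ be a simple reflection exchanging two adjacent eigenvalues with ratio $\beta$. By the Bernstein relation, $T_s$ preserves $\widehat M_\omega\oplus\widehat M_{s\omega}$, and its diagonal entries are $(q-1)/(1-\beta^{\pm1})$. Since $(T_s-q)(T_s+1)=0$, the composite of the off-diagonal entries $\widehat M_\omega\to\widehat M_{s\omega}\to\widehat M_\omega$ is
\begin{equation}
\frac{(q-\beta)(q-\beta^{-1})}{(1-\beta)(1-\beta^{-1})}.
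\end{equation}
This is nonzero unless the two eigenvalues form a pair in $J$. The pairs in $J$ link the eigenvalues into chains, and the two members of $e$ lie in different chains. So by shuffling chains we find an $\omega$ with $\widehat M_\omega\ne0$ in which the members of $e$ are adjacent. For the reflection exchanging them, (5) has valuation $1$. But $T_s$ is self-adjoint, so its two off-diagonal entries have the same valuation. This is a contradiction.

\emph{Step 6. Conclusion.} Apply the construction of Step 3 to the branch on which all $L_e$ vanish, and let $\rho'$ be the representation at $\zeta_N$ for suitable large $N$. For general $\zeta$, the restriction of $\zeta$ at $v\in S$ lies on the component containing the distinguished branch, and on no other. So the same holds for $\rho'$. By Proposition 2.4, $\rho'\sim r_v$ at the original places. At the added places $\rho'$ is unramified, and by Step 2 we may assume that its Frobenius traces there are nonzero.

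The image of $\rho'$ contains a lift of $\mu_{e_0}^D$, which we may assume diagonal. The Lie algebra of the Zariski closure is reductive and is normalized by this group. So it is a sum of diagonal matrices and root spaces, and its irreducible constituents are blocks of coordinates, on each of which it contains $\mathfrak{sl}$. They are not isomorphic to one another, because the Hodge--Tate weights are distinct. So $G_F$ permutes the blocks transitively, and reduction modulo $\varpi$ shows that it does so through $P$. If there were several blocks, some element of $P$ would fix none, and one of the chosen traces would vanish. Hence the closure contains $\mathrm{SL}_D$. A last base change, with group $\mathbb F_{2^a}^\times$, makes $F_1/F$ abelian.
\end{proof}

We finish with the proof of Proposition 0.4.

\begin{proposition}
Let $\rho:G_F\to\GL_n(E)$ be polarized, unramified almost everywhere, and de Rham with distinct Hodge--Tate weights. Suppose that $\rho$ is absolutely irreducible and that its image is a pro-$2$ group with connected Zariski closure. Then $\rho$ is automorphic.
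\end{proposition}

\begin{proof}
We first find a self-dual lattice on which $G_F$ acts trivially modulo $\varpi$. The image is unipotent modulo $\varpi$ in some basis. Rescaling this basis by small fractional powers of $\varpi$, we get a norm for which $\|\rho(g)-1\|<1$ for all $g$. The dual norm has the same property. So does the geometric mean of the two norms, computed in a basis which is orthogonal for both. This mean is self-dual, and after enlarging $E$ it comes from a lattice.

After a base change, we have a set $S$ as in \S3 outside which $\rho$ is unramified. Put $D=4n$ and $\eta=\bigoplus_{i=0}^3\epsilon^{Ai}$, with $A$ large. Apply Proposition 4.1 to $r_v=\rho_v\otimes\eta$. We get $F_1$, $\theta_0$ and $\rho'$. We may assume that $F^+$ has at least $D!$ places above $2$. Choose a field $F'\subset F_1$ of degree $n$ over $F$.

Choose polarized algebraic characters $\theta'$ of $G_{F'}$ and $\theta$ of $G_{F_1}$ as follows. Above the chosen place over each $v|2$, the Hodge--Tate weights of $\theta'$ are those of the $\epsilon^{4Aj}$ with $0\le j<n$, and the weights of $\theta$ are those of the $\epsilon^{Aj}$ with $0\le j<D$. As $v$ varies, we use every assignment of these weights to the places above $v$. We choose the multipliers so that
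$$x=\rho'\otimes\Ind_{F'}^F\theta',\qquad y=\rho\otimes\Ind_{F_1}^F\theta$$
both have $w=1-nD$. Twisting by characters of odd order, we arrange that $\bar\theta'=1$ and $\bar\theta=\bar\theta_0$.

We check the hypotheses of Proposition 3.5. Both $x$ and $y$ have self-dual lattices with reduction $(\Ind\,\bar\theta_0)^{\oplus n}$. The representation $x$ is automorphic, by abelian base change and automorphic induction. At each $v\in S$, the representations $\Ind\,\theta$ and $\eta\otimes\Ind\,\theta'$ are sums of characters which potentially differ by unramified characters. Since $\rho'\sim\rho\otimes\eta$, a product of families shows that $x\sim y$. At the other places both are potentially unramified.

Let $\Sigma\ne\Sigma'$ be two cosets of a subgroup of $\mathrm{Gal}(F_1/F)$. The character $\prod_{\gamma\in\Sigma}\theta^\gamma/\prod_{\gamma\in\Sigma'}\theta^\gamma$ is pure of weight $0$, and by our assignments it has a nonzero Hodge--Tate weight. So it has infinite order on $G_\infty\cap G_{F_1}$. Since $\rho$ is irreducible on this group, the case of the trivial subgroup shows that $y$ is irreducible on $G_\infty$.

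Let $g\in G_\infty$ have order $e$ in $\mathrm{Gal}(F_1/F)$. The eigenvalues of $y(g)$ are the products of the eigenvalues of $\rho(g)$ with the $e$-th roots of certain numbers $\Theta_\Sigma(g)$, one for each coset $\Sigma$ of the subgroup generated by $g$. They are distinct unless $\rho(g)^e$ has a repeated eigenvalue, or some $\Theta_\Sigma(g)/\Theta_{\Sigma'}(g)$ is a ratio of eigenvalues of $\rho(g)^e$.

The Lie algebra of the image of $G_\infty\cap G_{F_1}$ under $\rho$ and the $\theta^\gamma$ is reductive. By Sen's theorem the connected Zariski closure of $\rho$ contains elements with distinct eigenvalues. So a small move in the semisimple part removes the first possibility. A small move in the centre changes $\rho(g)$ only by a scalar, and removes the second by the preceding paragraph. Thus the elements with distinct eigenvalues in $y$ form a dense open subset of $G_\infty$. The same arguments apply to $x$.

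By Proposition 3.5, $y=\Ind_{F_1}^F(\rho\otimes\theta)$ is automorphic. By \cite{BLGGT} \S2.2, so is $\rho\otimes\theta$ over $F_1$. Untwisting and descending, we see that $\rho$ is automorphic over the original field.
\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[ANT]{ANT} P. Allen, J. Newton and J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).
\bibitem[BC]{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[Be]{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, AMS, 1990.
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLL]{BLL} R. Bartlett, B. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.
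\bibitem[Br]{Br} R. Breusch, \emph{Zur Verallgemeinerung des Bertrandschen Postulates}, Math. Z. 34 (1932).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Co]{Co} P. Colmez, \emph{Une construction de $B_{\rm dR}^+$}, Rend. Semin. Mat. Univ. Padova 128 (2012).
\bibitem[DT]{DT} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
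\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem[FSY]{FSY} J. Fres\'an, C. Sabbah and J.-D. Yu, \emph{Hodge theory of Kloosterman connections}, Duke Math. J. 171 (2022).
\bibitem[FW]{FW} L. Fu and D. Wan, \emph{Functional equations of $L$-functions for symmetric products of the Kloosterman sheaf}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[G]{G} A. Gabrielov, \emph{Intersection matrices for certain singularities}, Funct. Anal. Appl. 7 (1973).
\bibitem[HS]{HS} K. Hulek, J. Spandaw, B. van Geemen and D. van Straten, \emph{The modularity of the Barth--Nieto quintic and its relatives}, Adv. Geom. 1 (2001).
\bibitem[K]{K} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[La]{La} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.
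\bibitem[Li]{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem[LTY]{LTY} Z. L. Lim, F.-T. Tu and J.-D. Yu, \emph{Galois representations and modularity for twisted moments of Kloosterman sums}, arXiv:2609.13576.
\bibitem[Ma]{Ma} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[OA]{OA} OpenAI, \emph{Fontaine--Mazur modularity at the prime 2}, preprint, 2026.
\bibitem[Pa]{Pa} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
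\bibitem[PT]{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem[T1]{T1} J. Thorne, \emph{A 2-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. 285 (2017).
\bibitem[T2]{T2} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186.
\bibitem[Y]{Y} Z. Yun, \emph{Galois representations attached to moments of Kloosterman sums and conjectures of Evans}, with an appendix by C. Vincent, Compos. Math. 151 (2015).
\end{thebibliography}

\end{document}
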